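\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\En}{\mathcal E}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\bD}{\bar\Delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1}: {\it #2}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

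\title[Jacobian determinant inequalities on non-ideal manifolds]{Jacobian determinant inequalities on non-ideal sub-Riemannian manifolds with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a weighted Jacobian determinant inequality on every complete sub-Riemannian manifold, for every optimal transport problem that is well posed. No assumption is made on the step, the corank or the abnormal geodesics. On Lie groups, and in particular on all Carnot groups, an integrated form of the inequality holds without well-posedness. On Carnot groups of step two we obtain a further inequality whose exponent and weights are adapted to the rank of each geodesic; it contains the theorem of Balogh, Krist\'aly and Sipos for corank 1. As applications, the measure contraction property of any Carnot group is shown to be equivalent to the geodesic Brunn--Minkowski inequality with the same exponent, and to imply entropy and Borell--Brascamp--Lieb inequalities.
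\end{abstract}

\maketitle

\section{Introduction}

Let $\mu_0,\mu_1$ be absolutely continuous probability measures on an $n$-dimensional geodesic space, and suppose that they are joined by an optimal map $\psi$ with interpolants $\psi_s$, $s\in(0,1)$. A Jacobian determinant inequality is an estimate
\begin{equation}\label{general}
\Jac(\psi_s)(x)^{\frac1n}\ge \tau_{1-s}+\tau_s\Jac(\psi)(x)^{\frac1n}\quad\text{for $\mu_0$-a.e. }x,
\end{equation}
in which the weights depend only on the geodesic from $x$ to $\psi(x)$. The Riemannian case is due to Cordero-Erausquin, McCann and Schmuckenschl\"ager \cite{CMS}, and it underlies the curvature-dimension condition of Lott, Sturm and Villani.

That condition fails on the Heisenberg groups, as Juillet \cite{Ju} showed. Balogh, Krist\'aly and Sipos nevertheless proved \eqref{general}, with new weights, on the Heisenberg groups \cite{BKS1} and on corank 1 Carnot groups \cite{BKS2}. Barilari and Rizzi \cite{BR} proved it on all \emph{ideal} sub-Riemannian manifolds, that is, on complete manifolds with no nonconstant abnormal minimizers. Later work rests on these two cases: see Milman \cite{Mi}, Barilari, Mondino and Rizzi \cite{BMR}, and the extension to ideal sub-Finsler manifolds by Lin \cite{Lin}. To our knowledge, the non-ideal spaces treated so far are products of an ideal space with a Euclidean one. Already the free group of step two and rank three is not of this kind. The treatment of abnormal minimizers is posed as an open problem in \cite[Section 1]{BR}, together with the question whether Carnot groups satisfy a geodesic Brunn--Minkowski inequality.

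The difficulty is that a positive amount of mass may travel along abnormal geodesics. The potentials are then not known to be semiconcave, and the transport map is not known to be differentiable. In this paper we remove the ideality assumption without differentiating that map.

We first fix the notation. Let $M$ be a connected $n$-manifold with a smooth positive measure $\m$. Let $X_1,\dots,X_k$ be smooth bracket-generating vector fields whose Carnot--Carath\'eodory distance $d$ is complete. We write $H(\lambda)=\frac12\sum_i\la\lambda,X_i\ra^2$ for the Hamiltonian, $\Phi_t$ for its flow and $\pi:T^*M\to M$ for the projection. A \emph{geodesic} is a minimizing curve $\gamma:[0,1]\to M$ of constant speed, and $\gamma^-$ is the reversed curve. Geodesics carry the uniform topology.

Let $\lambda_t=\Phi_t(\lambda_0)$ be a normal lift of $\gamma$. Denote by $N_{a,b}:T^*_{\gamma_a}M\to T_{\gamma_b}M$ the differential at $\lambda_a$ of the restriction of $\pi\circ\Phi_{b-a}$ to the fibre. Put
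\[
\Delta(a,b)=|\det N_{a,b}|,
\]
the determinant being computed with $\m$ and its dual density. We call $\gamma$ \emph{regular} if it is the only geodesic between its endpoints and has a normal lift with $\Delta(0,1)\neq0$; this means that $\gamma_1$ is not in the cut locus of $\gamma_0$. The \emph{distortion coefficient} of an arbitrary geodesic $\gamma$ is
\begin{equation}\label{tau}
\tau_s(\gamma)=\sup_{\mathcal U}\ \inf\Big\{\Big(\frac{\Delta_\eta(0,s)}{\Delta_\eta(0,1)}\Big)^{\frac1n}:\ \eta\in\mathcal U\text{ regular}\Big\}\in[0,\infty],
\end{equation}
where $\mathcal U$ runs over the neighborhoods of $\gamma$. Thus $\tau_s$ is the lower semicontinuous extension of the coefficient used in \cite{BKS2,BR} outside the cut locus.

Throughout, $\mu_0=\rho_0\m$ and $\mu_1=\rho_1\m$ are compactly supported probability measures. An \emph{optimal plan} is a probability measure $\Pi$ on geodesics under which $(\gamma_0,\gamma_1)$ is an optimal coupling of $\mu_0,\mu_1$ for the cost $d^2/2$. We denote by $\mu_s$ the law of $\gamma_s$ and by $\rho_s$ the density of its absolutely continuous part. We set $\rho_s=\infty$ on an $\m$-null set carrying the singular part.

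We say that the transport is \emph{well posed} if there is only one optimal plan, and it is concentrated on a Borel set on which both $\gamma\mapsto\gamma_0$ and $\gamma\mapsto\gamma_1$ are injective. Then $\mu_0$-a.e. $x$ determines a geodesic $\gamma^x$. We put $\psi_s(x)=\gamma^x_s$ and $\psi=\psi_1$ and, as in \cite{BKS2}, we understand Jacobians as ratios of densities:
\[
\Jac(\psi_s)(x)=\frac{\rho_0(x)}{\rho_s(\psi_s(x))}.
\]
Our main result is the following.

\begin{theorem}\label{T1}{\bf (Jacobian determinant inequality)}
Let $M$ be a complete sub-Riemannian manifold, and assume that the transport from $\mu_0$ to $\mu_1$ is well posed. Then for every $s\in(0,1)$,
\begin{equation}\label{main}
\Jac(\psi_s)(x)^{\frac1n}\ge\tau_{1-s}\big((\gamma^x)^-\big)+\tau_s(\gamma^x)\Jac(\psi)(x)^{\frac1n}\quad\text{for $\mu_0$-a.e. }x.
\end{equation}
\end{theorem}

The transport is well posed whenever $d^2$ is locally Lipschitz in charts outside the diagonal; see Agrachev and Lee \cite{AL} and Figalli and Rifford \cite[Theorem 3.2]{FR}. This covers all ideal, all two-generating and all medium-fat structures. Well-posedness is an open problem for general Carnot groups, but on groups we can do without it.

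\begin{theorem}\label{T2}{\bf (Integrated inequality)}
Assume that $M$ is a Lie group and the $X_i$ are left-invariant, or that the transport from $\mu_0$ to $\mu_1$ is well posed. Then there is an optimal plan $\Pi$ such that, for every $s\in(0,1)$ and every Borel function $h\ge0$,
\begin{equation}\label{integrated}
\int_M h\dd\m\ge\int h(\gamma_s)\left(\frac{\tau_{1-s}(\gamma^-)}{\rho_0(\gamma_0)^{1/n}}+\frac{\tau_s(\gamma)}{\rho_1(\gamma_1)^{1/n}}\right)^{n}\dd\Pi(\gamma).
\end{equation}
\end{theorem}

Let $Z_s(A,B)$ be the set of points $\gamma_s$, where $\gamma$ is a geodesic from $A$ to $B$. The \emph{measure contraction property} $\MCP(0,N)$ means here that $\m(Z_s(\{x\},B))\ge s^N\m(B)$ for all $x\in M$, all Borel sets $B$ and all $s\in(0,1)$. It implies $\tau_s\ge s^{N/n}$. By Badreddine and Rifford \cite[Theorems 1 and 2]{BaR}, it holds for some $N$ on every compact real-analytic manifold with a two-generating distribution of constant rank. It also holds on every Carnot group whose distance is locally Lipschitz outside the diagonal, and so on every Carnot group of step two.

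Along abnormal geodesics of a corank 1 group, \cite{BKS2} gives the weight $s$, which is larger than \eqref{tau}. Our third result extends this phenomenon to arbitrary corank. The \emph{rank} $r$ of a geodesic is the rank of the differential of the end-point map at its control, so that $r<n$ exactly for abnormal geodesics. The maps $N_{a,b}$ then reduce to maps between $r$-dimensional spaces. Their determinants $\bD(a,b)$ are defined in \S\ref{jacobi}, and $\bD=\Delta$ when $r=n$.

\begin{theorem}\label{T3}{\bf (Inequality adapted to the rank)}
Assume that the $X_i$ are real-analytic and two-generating, and that $\MCP(0,N)$ holds for some $N$. For example, $M$ may be any Carnot group of step two. Let $\varphi(x)=\min_{y\in\supp\mu_1}\{\frac12d^2(x,y)-\varphi^c(y)\}$ be a Kantorovich potential, and let $s\in(0,1)$. For $\mu_0$-a.e. $x$, the geodesic $\gamma^x$ has a normal lift starting at $-d\varphi(x)$. Along this lift $\bD(0,1)>0$ and
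\begin{equation}\label{reduced}
\Jac(\psi_s)(x)^{\frac1r}\ge\left(\frac{\bD(s,1)}{\bD(0,1)}\right)^{\frac1r}+\left(\frac{\bD(0,s)}{\bD(0,1)}\right)^{\frac1r}\Jac(\psi)(x)^{\frac1r},
\end{equation}
where $r=r(x)$ is the rank of $\gamma^x$.
\end{theorem}

Theorem \ref{T3} contains \cite[Theorem 1.1]{BKS2}; see Remark \ref{corank1}. Theorem \ref{T2} implies that, on \emph{every} Carnot group, $\MCP(0,N)$ is equivalent to
\begin{equation}\label{BM}
\m(Z_s(A,B))^{\frac1n}\ge(1-s)^{\frac Nn}\m(A)^{\frac1n}+s^{\frac Nn}\m(B)^{\frac1n}
\end{equation}
for all nonempty Borel sets $A,B$ and all $s\in(0,1)$. In \cite{BR} this equivalence is proved for ideal structures. The Brunn--Minkowski question raised there thus has a positive answer for all groups of step two. Some hypothesis is needed in higher step, since Borza and Rizzi \cite{BoR} showed that the measure contraction property can fail, for instance on the Engel group. By Rizzi and Zhang \cite{RZ}, it can also fail on smooth manifolds of step two. Theorem \ref{T2} applies in both situations, but its weights then have no lower bound of the form $s^{N/n}$. We make no claim about transports that are not well posed on manifolds other than Lie groups.

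Let us describe the method. We allow the mass to make a short Riemannian step, of duration $\eps$, before and after its sub-Riemannian motion. This is an inf-convolution of the cost in the spirit of Lasry and Lions \cite{LL}. Unlike the Riemannian approximation of \cite{AR,BKS1}, it leaves the geodesics in the middle sub-Riemannian. The middle part of the new transport is bi-Lipschitz, so the determinant argument of \cite{CMS,BR} applies to it. However, its marginals are no longer $\mu_0$ and $\mu_1$, and their weak convergence does not suffice to pass to the limit. The main new point is that they converge \emph{in total variation}, provided that the two Riemannian metrics are matched by the flow of the control. On a Lie group, a right-invariant metric is matched with itself along every curve.

Section \ref{prelim} collects the facts on geodesics and Jacobi fields that we need. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{proof1}, and Theorem \ref{T3} in Section \ref{proof2}. Section \ref{appl} contains the applications.

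\section{Preliminaries}\label{prelim}

\subsection{Controls, geodesics and optimal plans}
We refer to \cite{ABB} for the standard facts in this subsection. For a control $u\in L^2([a,b],\R^k)$, let $P^u_{t,t'}$ be the flow of $\sum_iu_iX_i$ from time $t$ to time $t'$, and let $\En_{a,b}(u)=\frac12\int_a^b|u|^2$. By completeness, these flows are diffeomorphisms of $M$. The map $(x,u)\mapsto P^u_{a,b}(x)$ is smooth. Its derivatives are bounded when $x$ stays in a compact set and $u$ in a bounded set. Moreover,
\[
d^2(x,P^u_{a,b}(x))\le2(b-a)\En_{a,b}(u).
\]

The geodesics with endpoints in a compact set form a compact set. Each geodesic $\gamma$ has a unique control $u_\gamma$ of norm $d(\gamma_0,\gamma_1)$. If $\gamma^j\to\gamma$, then every weak limit of $u_{\gamma^j}$ is a control of $\gamma$ of at most that norm. Since the norms converge, $u_{\gamma^j}\to u_\gamma$ strongly. Hence the isomorphism
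\[
L_\gamma=dP^{u_\gamma}_{0,1}(\gamma_0):T_{\gamma_0}M\to T_{\gamma_1}M
\]
depends continuously on $\gamma$.

Let $\gamma:[a,b]\to M$ have control $u$, and let $\mathcal D$ be the differential of $(x,v)\mapsto P^v_{a,b}(x)$ at $(\gamma_a,u)$. The covectors $\lambda_a,\lambda_b$ are the ends of a normal lift of $\gamma$ with $u_i=\la\lambda,X_i\ra$ if and only if
\begin{equation}\label{multiplier}
\la u,v\ra_{L^2}=\la\lambda_b,\mathcal D(\xi,v)\ra-\la\lambda_a,\xi\ra\quad\text{for all }(\xi,v).
\end{equation}
In this case $\lambda_t=(P^u_{t,b})^*\lambda_b$. In particular, suppose that $f_a,f_b$ are differentiable at $\gamma_a,\gamma_b$ and that
\[
(x,v)\mapsto f_a(x)+\En_{a,b}(v)-f_b(P^v_{a,b}(x))
\]
has a local minimum at $(\gamma_a,u)$. Then $\gamma$ has a normal lift from $df_a(\gamma_a)$ to $df_b(\gamma_b)$. We call this the \emph{multiplier rule}.

If $\gamma$ is regular, the geodesics from $\gamma_0$ to points near $\gamma_1$ are unique and are given by a local inverse of the exponential map. The map sending their endpoint to their position at time $s$ has Jacobian $\Delta(0,s)/\Delta(0,1)$ at $\gamma_1$. Applying the measure contraction property to small balls about $\gamma_1$ and using \eqref{tau}, we get
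\begin{equation}\label{mcp}
\MCP(0,N)\quad\Longrightarrow\quad\tau_s(\gamma)\ge s^{N/n}\ \text{ for every geodesic }\gamma.
\end{equation}

\begin{lemma}\label{inj}
If the transport is well posed and $s\in(0,1)$, then $\gamma$ is a Borel function of $\gamma_s$ for $\Pi$-a.e. $\gamma$.
\end{lemma}

\begin{proof}
Take two samples of $\Pi$ that agree at time $s$ and are conditionally independent given this point. Follow the first on $[0,s]$ and the second on $[s,1]$. The resulting curve has endpoint laws $\mu_0,\mu_1$ and the same mean energy as $\gamma$. Its law is therefore an optimal plan, and so equals $\Pi$. Thus $\gamma_0$ and $\gamma_1$ are conditionally independent given $\gamma_s$. Each of them determines $\gamma$, so the conditional law of $\gamma$ is a Dirac mass.
\end{proof}

\subsection{Jacobi fields in moving coordinates}\label{jacobi}
Let $\gamma$ be the projection of a normal extremal $\lambda$ with control $\bar u$, and choose a chart centered at $\gamma_0$. Composing it with $P^{\bar u}_{t,0}$ gives coordinates $q$ near $\gamma_t$, which we call \emph{moving coordinates}. We write $\m=w(t,q)\dd q$. Let $Y(t,q)$ be the matrix whose columns $Y_i$ represent the $X_i$. A curve with control $u$ satisfies $\dot q=Y(u-\bar u)$, and the normal extremals are the solutions of
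\begin{equation}\label{ham}
\dot q=Y(u-\bar u),\qquad \dot p=-\sum_i(u_i-\bar u_i)DY_i^Tp,\qquad u=Y^Tp.
\end{equation}
The extremal $\lambda$ is a constant solution $(0,\bar p)$. The linearization of \eqref{ham} along any solution is
\begin{equation}\label{lin}
\dot{\delta q}=W\delta q+Y\delta u,\qquad \dot{\delta p}=-W^T\delta p-B^T\delta u-Z\delta q,\qquad \delta u=B\delta q+Y^T\delta p.
\end{equation}
Here $W=\sum_i(u_i-\bar u_i)DY_i$, $Z=\sum_i(u_i-\bar u_i)D_q^2\la p,Y_i\ra$, and $B$ has rows $p^TDY_i$. The matrix $N_{a,b}$ sends $\delta p(a)$ to $\delta q(b)$ for solutions with $\delta q(a)=0$. We have $\Delta(a,b)=w_aw_b|\det N_{a,b}|$, where $w_t$ is the value of $w$ along the curve. As the flow is symplectic, $N_{b,a}=-N_{a,b}^T$. Hence $\Delta_{\gamma^-}(0,1-s)=\Delta_\gamma(s,1)$.

Consider any system of the form \eqref{lin} with $Z$ symmetric. Suppose that it has a matrix solution $(A_t,S_tA_t)$ with $A_t$ invertible and $S_t$ symmetric on the whole interval. Substitution gives the Riccati equation
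\begin{equation}\label{riccati}
\dot S=-SW-W^TS-Z-(B+Y^TS)^T(B+Y^TS).
\end{equation}
For any solution of \eqref{lin}, the covector $z=\delta p-S\delta q$ satisfies
\begin{equation}\label{adjoint}
\dot z=-W^Tz-(B^T+SY)Y^Tz .
\end{equation}
Thus $A^Tz$ is constant, and $\frac{d}{dt}(A^{-1}\delta q)=A^{-1}YY^Tz$. This yields the classical formula
\begin{equation}\label{gram}
N_{a,b}=A_b\,G(a,b)\,A_a^T,\qquad G(a,b)=\int_a^bA_t^{-1}YY^TA_t^{-T}\dd t\ \ge0\quad(a<b).
\end{equation}
We shall combine it with Minkowski's determinant inequality, as is done in \cite{CMS} and \cite{BR}.

\begin{lemma}\label{mink}
Assume that such a solution exists along $\lambda$ on $[0,1]$, and put $J_t=w_t|\det A_t|$. Then
\[
(\Delta(0,1)J_s)^{\frac1n}\ge(\Delta(s,1)J_0)^{\frac1n}+(\Delta(0,s)J_1)^{\frac1n}.
\]
If $\gamma$ is not abnormal, then $\Delta(0,1)>0$.
\end{lemma}

\begin{proof}
By \eqref{gram}, $\Delta(a,b)=J_aJ_b\det G(a,b)$. The inequality is Minkowski's inequality for the sum $G(0,1)=G(0,s)+G(s,1)$, multiplied by $(J_0J_sJ_1)^{1/n}$.

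Suppose that $G(0,1)v=0$ with $v\ne0$. Then $z=A^{-T}v$ satisfies $Y^Tz\equiv0$. Since $W=0$ along $\lambda$, \eqref{adjoint} shows that $z$ is constant. So $z$ annihilates the image of the differential $\delta u\mapsto\int_0^1Y(t,0)\delta u\dd t$ of the end-point map, and $\gamma$ is abnormal.
\end{proof}

We now define the reduced determinants. The image of the differential just written is the span $K$ of the vectors $Y_i(t,0)$, $t\in[0,1]$, and $r=\dim K$. Choose the chart so that $K=\R^r\times\{0\}$. Let $\bar Y$ consist of the first $r$ rows of $Y(t,0)$, and $\bar B$ of the first $r$ columns of $B$. The \emph{reduced system} is \eqref{lin} in dimension $r$, with coefficients $\bar Y,\bar B$ and $W=Z=0$. Let $\bar N_{a,b}$ be its analogue of $N_{a,b}$.

Along $\lambda$, a solution of \eqref{lin} with $\delta q(a)=0$ has $\delta q\in K$ at all times, and the last $n-r$ components of $\delta p$ do not affect $\delta u$. Therefore $N_{a,b}=\diag(\bar N_{a,b},0)$. We set
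\begin{equation}\label{defred}
\bD(a,b)=w_aw_b|\det\bar N_{a,b}|.
\end{equation}
A change of chart multiplies all these numbers by the same positive constant, and so does an affine change of time. Hence the ratios in \eqref{reduced} are well defined.

If the structure is analytic, so is $t\mapsto Y(t,0)$. In that case
\begin{equation}\label{span}
K=\operatorname{span}\{Y_i(t,0):t\in I,\ 1\le i\le k\}\quad\text{for every nontrivial interval }I.
\end{equation}
The solution of the reduced system with $A_0=I$, $S_0=0$ is invertible on a short interval $[0,t]$. The second part of the proof of Lemma \ref{mink}, with \eqref{span}, then gives
\begin{equation}\label{short}
\bD(0,t)>0\quad\text{for all small }t>0.
\end{equation}

\subsection{The inequality along a field of extremals}
Let $\chi$ be a smooth function near a point $z_0$, and put $T^\chi_t=\pi\circ\Phi_t\circ d\chi$. We call $\chi$ \emph{non-focal} at $z_0$ if $dT_t^\chi(z_0)$ is invertible for all $t\in[0,1]$. The formula
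\begin{equation}\label{char}
\chi_t(T_t^\chi(z))=\chi(z)+tH(d\chi(z))
\end{equation}
then defines a smooth solution of $\partial_t\chi_t+H(d\chi_t)=0$ near the graph of $t\mapsto T_t^\chi(z_0)$. It satisfies $d\chi_t\circ T^\chi_t=\Phi_t\circ d\chi$. Differentiating $\Phi_t\circ d\chi$ at $z_0$ gives a solution $(A_t,S_tA_t)$ as above, where $S_t$ is the coordinate Hessian of $\chi_t$. For a curve $\eta$ with control $u$ and with graph in the domain of $\chi_t$, the Hamilton--Jacobi equation gives
\begin{equation}\label{calib}
\chi_1(\eta_1)-\chi_0(\eta_0)=\En_{0,1}(u)-\frac12\int_0^1\sum_i\big(u_i-X_i\chi_t(\eta_t)\big)^2\dd t.
\end{equation}

We use the following result of Agrachev, Barilari and Rizzi: for every $x\in M$, the covectors whose normal extremals project to curves that are not abnormal on $[0,1]$ are dense in $T_x^*M$. Indeed, the ample covectors form a nonempty Zariski open set, and ample curves are not abnormal; see \cite[Chapter 5 and Proposition 3.6]{ABR}.

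\begin{proposition}\label{field}
Let $\chi$ be non-focal at $z_0$. Assume that $\gamma_t=T_t^\chi(z_0)$ is a geodesic, and that it is the only one between its endpoints. Then the Jacobians at $z_0$ with respect to $\m$ satisfy
\[
\Jac(T_s^\chi)^{\frac1n}\ge\tau_{1-s}(\gamma^-)+\tau_s(\gamma)\Jac(T_1^\chi)^{\frac1n}.
\]
\end{proposition}

\begin{proof}
Adding small linear functions to $\chi$ in a chart, we obtain $\chi^j\to\chi$ such that the curves $\gamma^j_t=T_t^{\chi^j}(z_0)$ are not abnormal. For large $j$, the function $\chi^j$ is non-focal at $z_0$, and the $\chi^j_t$ are defined on a common neighborhood of the graph of $\gamma$.

Let $\eta^j$ be any geodesic from $z_0$ to $\gamma^j_1$. By compactness and the uniqueness of $\gamma$, we have $\eta^j\to\gamma$. So \eqref{calib} applies to $\chi^j$ and to both $\eta^j$ and $\gamma^j$. For $\gamma^j$ the last integral vanishes. Since $\eta^j$ minimizes the energy, the integral vanishes for $\eta^j$ too. Thus the two curves solve the same differential equation, and $\eta^j=\gamma^j$.

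Together with the last assertion of Lemma \ref{mink}, this shows that $\gamma^j$ is regular. Divide the inequality of Lemma \ref{mink} for $\gamma^j$ by $(\Delta_{\gamma^j}(0,1)J_0)^{1/n}$, and let $j\to\infty$.
\end{proof}

\section{Proof of the Jacobian determinant inequality (Theorems \ref{T1} and \ref{T2})}\label{proof1}

\subsection{The regularized transport}
Fix a complete Riemannian metric $g_0$ on $M$, with distance $d_0$. The \emph{data} of the regularization are a second metric $g_1$, with distance $d_1$, and two functions $f_0,f_1\in C_c^\infty(M)$. We assume that, for some $\Lambda\ge1$,
\[
\Lambda^{-1}g_0\le g_1\le\Lambda g_0,\qquad |df_0|,|df_1|\le\Lambda.
\]
The functions $f_i$ are needed only in Section \ref{proof2}; for Theorems \ref{T1} and \ref{T2} they may be taken to be zero. In this subsection, constants $C$ depend on the data only through $\Lambda$. The symbol $o(1)$ denotes a quantity that tends to zero as $\eps\to0$ with the data fixed, uniformly over the curves considered.

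For $\eps>0$ define
\[
\ell_0(x,z)=\frac{d_0^2(x,z)}{2\eps}+f_0(z)-f_0(x),\qquad \ell_1(z,y)=\frac{d_1^2(z,y)}{2\eps}+f_1(y)-f_1(z).
\]
For $x\in\supp\mu_0$, $y\in\supp\mu_1$ and a geodesic $\eta$, put
\[
\mathcal A(x,\eta,y)=\ell_0(x,\eta_0)+\tfrac12d^2(\eta_0,\eta_1)+\ell_1(\eta_1,y),\qquad c_\eps(x,y)=\min_\eta\mathcal A(x,\eta,y).
\]
Since $c_\eps\le d^2/2$, every minimizer satisfies
\begin{equation}\label{disp}
d_0(x,\eta_0)+d_1(\eta_1,y)\le C\sqrt\eps.
\end{equation}
The cost $c_\eps$ is continuous. Kantorovich duality \cite[Theorem 5.10]{Vi} gives continuous functions $\varphi_-,\varphi_+$ on the two supports such that $\varphi_+(y)-\varphi_-(x)\le c_\eps(x,y)$, with equality almost everywhere for an optimal coupling. We lift this coupling to a probability measure $Q$ on the compact set
\[
\Gamma=\{(x,\eta,y):\varphi_+(y)-\varphi_-(x)=\mathcal A(x,\eta,y)\}.
\]
Under $Q$, the points $x$ and $y$ have laws $\mu_0$ and $\mu_1$. For any optimal plan $\Pi$,
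\begin{equation}\label{upper}
\int\mathcal A\dd Q\le\int\tfrac12d^2(\gamma_0,\gamma_1)\dd\Pi.
\end{equation}
By \eqref{disp} and \eqref{upper}, every weak limit of the laws of $\eta$ as $\eps\to0$ is an optimal plan.

We measure the mismatch of the two metrics along $\eta$ by
\[
\omega(\eta)=\|L_\eta L_\eta^*-I\|,
\]
where the adjoint is taken with respect to $g_0$ at $\eta_0$ and $g_1$ at $\eta_1$.

\begin{proposition}\label{reg}
For small $\eps$ and all $t\in[0,1]$, the law of $\eta_t$ under $Q$ has a density $\sigma_t$ with respect to $\m$. Moreover, the following statements hold $Q$-almost everywhere.
\begin{itemize}
\item[(i)] For each fixed $s\in(0,1)$,
\[
\sigma_s(\eta_s)^{-\frac1n}\ge\tau_{1-s}(\eta^-)\sigma_0(\eta_0)^{-\frac1n}+\tau_s(\eta)\sigma_1(\eta_1)^{-\frac1n}.
\]
\item[(ii)] The point $x$ is a function of $\eta_0$, and $y$ is a function of $\eta_1$. There are positive functions $\alpha_0$ of $\eta_0$ and $\alpha_1$ of $\eta_1$ such that
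\begin{gather}
\sigma_0(\eta_0)\le\alpha_0\rho_0(x),\qquad\sigma_1(\eta_1)\le\alpha_1\rho_1(y),\label{dens}\\
\alpha_0^{1/n}+\alpha_1^{1/n}\le2+C\omega(\eta)+o(1).\label{key}
\end{gather}
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Gamma_t$ be the set of points $\eta_t$ with $(x,\eta,y)\in\Gamma$.

\step{1}{the middle part of the transport is bi-Lipschitz.}
Put
\[
U^x=\varphi_-(x)+\ell_0(x,\cdot),\qquad V^y=\varphi_+(y)-\ell_1(\cdot,y),\qquad U_0=\min_xU^x,
\]
and $U_t(z)=\inf_{z'}\{U_0(z')+d^2(z',z)/2t\}$ for $t>0$. By duality,
\begin{equation}\label{dual}
V^y(z')\le U_0(z)+\tfrac12d^2(z,z')\quad\text{for all }y,z,z'.
\end{equation}
Fix $(x,\eta,y)\in\Gamma$ and let $u=u_\eta$. By \eqref{disp}, $U^x$ is smooth near $\eta_0$ and $V^y$ is smooth near $\eta_1$. The multiplier rule gives a normal lift $\lambda$ of $\eta$ with $\lambda_0=dU^x(\eta_0)$ and $\lambda_1=dV^y(\eta_1)$. In particular, $|\lambda_0|+|\lambda_1|\le C/\sqrt\eps$. From \eqref{dual} and the definition of $U_t$ we get
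\[
V^y(P^u_{t,1}(z))-\En_{t,1}(u)\le U_t(z)\le U^x(P^u_{t,0}(z))+\En_{0,t}(u),
\]
with equality at $z=\eta_t$. Both outer functions have differential $\lambda_t$ at $\eta_t$. For fixed $\eps$, they are uniformly bounded in $C^2$ near that point. Hence $dU_t(\eta_t)=\lambda_t$ and, in charts,
\[
|U_t(z+h)-U_t(z)-\la dU_t(z),h\ra|\le C_\eps|h|^2\quad\text{for }z\in\Gamma_t\text{ and small }h.
\]
This implies that $dU_t$ is Lipschitz on $\Gamma_t$, by a familiar argument from weak KAM theory \cite{Fa}: compare the expansions about nearby points $z,z'\in\Gamma_t$ at $z'$ and at $z'+h$, where $|h|=|z-z'|$.

It follows that $T_t=\pi\circ\Phi_t\circ dU_0$ is a bi-Lipschitz map from $\Gamma_0$ onto $\Gamma_t$. Its inverse is $\pi\circ\Phi_{-t}\circ dU_t$, and $T_t(\eta_0)=\eta_t$. Any geodesic with the same endpoints as $\eta$ also gives a triple in $\Gamma$, so it has the same initial covector. Thus $\eta$ is the only geodesic between its endpoints.

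The formulas for $\lambda_0$ and $\lambda_1$ show that $x=F_0(\eta_0)$ and $y=F_1(\eta_1)$, where
\begin{equation}\label{outer}
F_0(z)=\exp^{g_0}_z\big(-\eps\nabla^{g_0}(U_0-f_0)(z)\big),\qquad F_1(z)=\exp^{g_1}_z\big(\eps\nabla^{g_1}(U_1-f_1)(z)\big).
\end{equation}
The map $F_i$ is Lipschitz on $\Gamma_i$. For a Borel set $E\subset\Gamma_i$, the area formula gives
\[
Q(\eta_i\in E)\le\mu_i(F_i(E))\le\int_E(\rho_i\circ F_i)\Jac(F_i)\dd\m.
\]
So $\sigma_0$ and $\sigma_1$ exist, and \eqref{dens} holds with $\alpha_i=\Jac(F_i)(\eta_i)$. These numbers are positive almost everywhere because $\sigma_i(\eta_i)$ is. Since $T_t$ is bi-Lipschitz, $\sigma_t$ exists as well, and
\begin{equation}\label{MA}
\sigma_0(\eta_0)=\sigma_t(\eta_t)\Jac(T_t)(\eta_0)\quad Q\text{-a.e.}
\end{equation}

\step{2}{proof of {\rm(i)}.}
The function $U_0$ is locally semiconcave, as squared Riemannian distances are. We apply Alexandrov's theorem \cite[Theorem 14.25]{Vi}. For $Q$-a.e. triple, $\eta_0$ is a density point of $\Gamma_0$, and there is a smooth function $\chi$ such that
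\[
U_0(z)=\chi(z)+o(|z-\eta_0|^2),\qquad dU_0(z)=d\chi(z)+o(|z-\eta_0|)\quad\text{as }z\to\eta_0,
\]
the second relation being restricted to $z\in\Gamma_0$. Hence $T_t$ and $T_t^\chi$ agree to first order at $\eta_0$ along $\Gamma_0$. Since $T_t^{-1}$ is Lipschitz and $\eta_0$ is a density point, $dT_t^\chi(\eta_0)$ is injective for \emph{every} $t\in[0,1]$. So $\chi$ is non-focal at $\eta_0$. Proposition \ref{field} and \eqref{MA} give (i).

\step{3}{proof of \eqref{key}.}
Let $\chi_t$ be given by \eqref{char}. Near $\eta_0$ and $\eta_1$ we have
\begin{equation}\label{three}
\chi_0\le U^x+o(|\cdot-\eta_0|^2),\qquad \chi_1\circ P^u_{0,1}\le\chi_0+\En_{0,1}(u),\qquad V^y\le\chi_1+o(|\cdot-\eta_1|^2),
\end{equation}
with equality at the base points. The first inequality follows from $U_0\le U^x$, and the second from \eqref{calib}. For the third, \eqref{dual} gives
\[
V^y(T_1^\chi(z))\le U_0(z)+H(d\chi(z))=\chi_1(T_1^\chi(z))+o(|z-\eta_0|^2).
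\]

Let $\Sigma_i=\eps\operatorname{Hess}^{g_i}\chi_i(\eta_i)$, viewed as a $g_i$-symmetric endomorphism, and let $L=L_\eta$. We take Hessians in \eqref{three}. The second derivatives of $P^u_{0,1}$ enter multiplied by $\eps\lambda_1$, which is $O(\sqrt\eps)$. We obtain
\begin{equation}\label{hess}
\Sigma_0\le I+o(1),\qquad L^*\Sigma_1L\le\Sigma_0+o(1),\qquad\Sigma_1\ge-I-o(1).
\end{equation}
As $L$ and $L^{-1}$ are bounded, these three inequalities imply
\begin{equation}\label{bounded}
\|\Sigma_0\|+\|\Sigma_1\|\le C.
\end{equation}

We have $dU_1\circ T_1=\Phi_1\circ dU_0$ and $d\chi_1\circ T_1^\chi=\Phi_1\circ d\chi$. So $dU_1$ and $d\chi_1$ agree to first order at $\eta_1$ along $\Gamma_1$. Therefore $\alpha_0$ and $\alpha_1$ may be computed by replacing $U_i$ with $\chi_i$ in \eqref{outer}. The vectors being exponentiated have length $O(\sqrt\eps)$, and their covariant derivatives are $-\Sigma_0+o(1)$ and $\Sigma_1+o(1)$. Hence
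\[
\alpha_0=|\det(I-\Sigma_0)|+o(1),\qquad\alpha_1=|\det(I+\Sigma_1)|+o(1).
\]
By \eqref{hess}, both matrices are positive semidefinite up to $o(1)$. The inequality of arithmetic and geometric means gives
\[
\alpha_0^{1/n}+\alpha_1^{1/n}\le2+\tfrac1n(\tr\Sigma_1-\tr\Sigma_0)+o(1).
\]
Finally, by \eqref{hess} and \eqref{bounded},
\[
\tr\Sigma_0+o(1)\ge\tr(\Sigma_1LL^*)\ge\tr\Sigma_1-C\omega(\eta).
\]
This proves \eqref{key}.
\end{proof}

\subsection{Strong convergence of the marginals}
We now choose a sequence of data, with a common $\Lambda$, and numbers $\eps_j\to0$. The corresponding objects carry the index $j$. We always take $\eps_j$ so small, given the $j$-th data, that the $o(1)$ terms above are at most $1/j$. We also arrange that
\begin{equation}\label{matched}
\int\omega_j\dd Q_j\to0,
\end{equation}
and that the law of $\eta$ under $Q_j$ converges weakly to an optimal plan $\Pi$. This is done as follows.

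\emph{Lie groups.} The flows $P^u_{a,b}$ are right translations. We take $g_1=g_0$ right-invariant and $f_0=f_1=0$. Then $\omega\equiv0$, and we only have to pass to a subsequence.

\emph{Well-posed transport.} For $\mu_1$-a.e. $y$, let $\gamma$ be the geodesic of $\Pi$ ending at $y$. Let $\hat g(y)$ be the inner product that makes $L_\gamma$ an isometry from $g_0$. This Borel field is uniformly comparable with $g_0$. We choose smooth metrics $g_1^j$, uniformly comparable with $g_0$, that converge to $\hat g$ at $\mu_1$-a.e. point. Then $\int\omega_j\dd\Pi\to0$. Let $f_0^j,f_1^j$ be arbitrary, with uniformly bounded differentials. For fixed $j$, the function $\omega_j$ is continuous, and the law of $\eta$ tends to the unique plan $\Pi$ as $\eps\to0$. So our requirements are met whenever each $\eps_j$ is small enough.

\begin{proposition}\label{TV}
For $i=0,1$ we have $\sigma_i^j\to\rho_i$ in $L^1(\m)$.
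\end{proposition}

\begin{proof}
Fix $\delta>0$. By Lusin's theorem there are compact sets $E_i$ with $\mu_i(E_i)\ge1-\delta$ on which $\rho_i$ is continuous. Let $\hat\rho_i^j(z)$ be the supremum of $\rho_i\mathbf 1_{E_i}$ over the closed $g_0$-ball of center $z$ and radius $C\sqrt{\eps_j}$, with $C$ large enough for \eqref{disp}. Since $\rho_i\mathbf 1_{E_i}$ is bounded, compactly supported and upper semicontinuous, $\hat\rho_i^j\to\rho_i\mathbf 1_{E_i}$ in $L^1(\m)$. By \eqref{dens},
\begin{equation}\label{inverse}
\int_{\{x\in E_0\}}\frac{\dd Q_j}{\alpha_0}\le\int\frac{\hat\rho_0^j(\eta_0)}{\sigma^j_0(\eta_0)}\dd Q_j\le\int_M\hat\rho_0^j\dd\m\longrightarrow\mu_0(E_0).
\end{equation}
The same estimate holds for $\alpha_1$ on $\{y\in E_1\}$.

The function $\vartheta(\alpha)=\alpha^{-1}+n\alpha^{1/n}-n-1$ is nonnegative on $(0,\infty)$, and it is bounded away from zero outside any neighborhood of $1$. Combining \eqref{inverse}, \eqref{key} and \eqref{matched}, we find
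\[
\limsup_j\Big(\int_{\{x\in E_0\}}\vartheta(\alpha_0)\dd Q_j+\int_{\{y\in E_1\}}\vartheta(\alpha_1)\dd Q_j\Big)\le n\big(2-\mu_0(E_0)-\mu_1(E_1)\big)\le2n\delta.
\]
As $\delta$ is arbitrary, $\alpha_0$ and $\alpha_1$ tend to $1$ in probability.

Where $x\in E_0$ and $\alpha_0\le1+\delta$, we have $\sigma_0^j(\eta_0)\le(1+\delta)\hat\rho_0^j(\eta_0)$. Therefore
\[
\int_M(\sigma_0^j-\rho_0)^+\dd\m\le\delta+Q_j(\alpha_0>1+\delta)+\int_M\big((1+\delta)\hat\rho_0^j-\rho_0\big)^+\dd\m.
\]
The upper limit of the right-hand side is at most $2\delta$. Both $\sigma_0^j$ and $\rho_0$ are probability densities, so the claim follows for $i=0$. The case $i=1$ is identical.
\end{proof}

\subsection{Passage to the limit}

\begin{lemma}\label{limit}
Let $\eta^j$ and $\gamma$ be random geodesics on one probability space. Assume that $\eta^j$ has the law of $\eta$ under $Q_j$, that $\gamma$ has law $\Pi$, and that $\eta^j\to\gamma$ almost surely.
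\begin{itemize}
\item[(i)] Along a subsequence, $\sigma_i^j(\eta_i^j)\to\rho_i(\gamma_i)\in(0,\infty)$ almost surely, for $i=0,1$.
\item[(ii)] Suppose that a Borel function $R\ge0$ satisfies $R(\gamma)\le\liminf_j1/\sigma_s^j(\eta_s^j)$ almost surely, along some subsequence. Then $\int h(\gamma_s)R\dd\Pi\le\int h\dd\m$ for every Borel $h\ge0$. If the transport is well posed, then $R(\gamma)\le1/\rho_s(\gamma_s)$ almost surely.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Markov's inequality, the probability that $|\sigma_i^j-\rho_i|>\delta\sigma_i^j$ at $\eta_i^j$ is at most $\|\sigma_i^j-\rho_i\|_{L^1}/\delta$. So $\rho_i(\eta_i^j)/\sigma_i^j(\eta_i^j)\to1$ in probability. For the sets $E_i$ of the last proof, the probability that $\eta_i^j\in E_i$ tends to $\mu_i(E_i)$. As $\rho_i$ is continuous on $E_i$, it follows that $\rho_i(\eta_i^j)\to\rho_i(\gamma_i)$ in probability.

(ii) If $h\ge0$ is continuous with compact support, Fatou's lemma gives
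\[
\int h(\gamma_s)R\dd\Pi\le\liminf_j\mathbb E\,\frac{h(\eta_s^j)}{\sigma_s^j(\eta_s^j)}\le\int_Mh\dd\m.
\]
This is an inequality between Radon measures, so it extends to Borel $h$. In the well-posed case, Lemma \ref{inj} gives $R(\gamma)=\hat R(\gamma_s)$ for a Borel function $\hat R$, and the inequality reads $\hat R\mu_s\le\m$. Hence $\hat R\le1/\rho_s$ at $\mu_s$-a.e. point.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Skorokhod's representation theorem provides random geodesics as in Lemma \ref{limit}. We combine Proposition \ref{reg}(i), Lemma \ref{limit}(i) and the lower semicontinuity of the coefficients. This shows that the hypothesis of Lemma \ref{limit}(ii) holds with
\[
R(\gamma)=\big(\tau_{1-s}(\gamma^-)\rho_0(\gamma_0)^{-1/n}+\tau_s(\gamma)\rho_1(\gamma_1)^{-1/n}\big)^n.
\]
The two conclusions of that statement are \eqref{integrated} and \eqref{main}. The plan $\Pi$ does not depend on $s$.
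\end{proof}

\section{Proof of the inequality adapted to the rank (Theorem \ref{T3})}\label{proof2}

Since the structure is two-generating, $d^2$ is locally Lipschitz in charts on all of $M\times M$; see \cite{AL} and \cite[Proposition 4.2]{FR}. So all transports between compactly supported, absolutely continuous measures are well posed. By Theorem \ref{T1} and \eqref{mcp}, every $\mu_t$ is absolutely continuous and, for $t<1$,
\begin{equation}\label{onesided}
\rho_t(\gamma_t)\le(1-t)^{-N}\rho_0(\gamma_0)\quad\Pi\text{-a.e.}
\end{equation}
We shall show that the regularized geodesics are $o(\sqrt\eps)$-close to the true ones. At this scale the abnormal directions separate from the Jacobi equation. The proof has four steps.

\step{1}{reduction to geodesics that extend backwards.}
Let $O$ be a compact neighborhood of $\supp\mu_0$. Put $\varphi_0=-\varphi$ and
\[
\varphi_t(z)=\min_{x\in O}\{\varphi_0(x)+d^2(x,z)/2t\},\qquad t\in(0,1].
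\]
These functions are locally Lipschitz. For $a<b$ they satisfy
\begin{equation}\label{HL}
\varphi_b(z')-\varphi_a(z)\le\frac{d^2(z,z')}{2(b-a)},
\end{equation}
where $z\in O$ if $a=0$. Equality holds at $(z,z')=(\gamma_a,\gamma_b)$ for $\Pi$-a.e. $\gamma$. For each $t$, Rademacher's theorem shows that $\varphi_t$ is differentiable at $\gamma_t$ almost surely. By the multiplier rule, $\gamma$ almost surely has a normal lift with $\lambda_0=-d\varphi(\gamma_0)$, and $\lambda_t=d\varphi_t(\gamma_t)$ almost surely for each $t$.

It is enough to prove that, for $0<a<s<1$ and $\Pi$-a.e. $\gamma$,
\begin{equation}\label{product}
\left(\frac{\bD(a,1)}{\rho_s(\gamma_s)}\right)^{\frac1r}\ge\left(\frac{\bD(s,1)}{\rho_a(\gamma_a)}\right)^{\frac1r}+\left(\frac{\bD(a,s)}{\rho_1(\gamma_1)}\right)^{\frac1r}.
\end{equation}
Indeed, inserting \eqref{onesided} and letting $a\to0$ along a sequence gives \eqref{product} for $a=0$. Applying this with $s=1/j$ and using \eqref{short}, we see that $\bD(0,1)>0$ almost surely. Division then gives \eqref{reduced}.

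We make the affine change of time that maps $[a,1]$ onto $[0,1]$, and we multiply the potentials and covectors by $1-a$. By \eqref{span}, the rank is the same on all subintervals. We must now prove \eqref{product} with $a=0$, and we may assume that the geodesics, their lifts and the potentials are defined on an interval $[-\theta,1]$ with $\theta>0$.

\step{2}{choice of the approximation.}
By mollification, we choose $f_i^j\in C_c^\infty(M)$ with uniformly bounded differentials such that $df_i^j\to d\varphi_i$ in $L^2(\mu_i)$. We use these functions in the construction of Section \ref{proof1}. By \eqref{HL}, the quantity
\[
\mathcal G(\eta)=\tfrac12d^2(\eta_0,\eta_1)-\varphi_1(\eta_1)+\varphi_0(\eta_0)
\]
is nonnegative. Write $b_i=f_i^j-\varphi_i$. The right-hand side of \eqref{upper} equals $\int\varphi_1\dd\mu_1-\int\varphi_0\dd\mu_0$, so \eqref{upper} becomes
\[
\int\Big(\mathcal G+\frac{d_0^2(x,\eta_0)+d_1^2(\eta_1,y)}{2\eps}\Big)\dd Q\le\int\big(b_0(x)-b_0(\eta_0)+b_1(\eta_1)-b_1(y)\big)\dd Q.
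\]
The function
\[
x\mapsto\frac1\eps\sup_{d_0(x,z)\le C\sqrt\eps}\Big\{|b_0(x)-b_0(z)|-\frac{d_0^2(x,z)}{4\eps}\Big\}
\]
is uniformly bounded. At a point of differentiability of $b_0$, its upper limit as $\eps\to0$ is at most $|db_0(x)|^2$. The same applies to $b_1$. Hence, if each $\eps_j$ is small enough,
\begin{equation}\label{gap}
\int\Big(\frac{\mathcal G}{\eps_j}+\frac{d_0^2(x,\eta_0)+d_1^2(\eta_1,y)}{4\eps_j^2}\Big)\dd Q_j\longrightarrow0.
\end{equation}
We also require that $\sqrt{\eps_j}\,\|f_i^j\|_{C^2}\to0$.

Disintegrating each $Q_j$ over $x$, we construct on one probability space a geodesic $\gamma$ with law $\Pi$ and triples $(\gamma_0,\eta^j,y^j)$ with law $Q_j$. Let $\lambda^j$ be the lift of $\eta^j$ from Proposition \ref{reg}. Along a subsequence, the following statements hold almost surely, with distances measured by $g_0$.
\begin{itemize}
\item[(a)] $\mathcal G(\eta^j)$, $\dist(\eta_0^j,\gamma_0)$ and $\dist(\eta_1^j,y^j)$ are $o(\eps_j)$.
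\item[(b)] $\lambda_0^j\to\lambda_0$, and the distance in $T^*M$ between $\lambda_1^j$ and $d\varphi_1(y^j)$ tends to zero.
\item[(c)] $\varphi_1(\exp^{g_0}_{y^j}v)=\varphi_1(y^j)+\la d\varphi_1(y^j),v\ra+o(1)|v|$, uniformly for $|v|\le\eps_j^{1/4}$.
\end{itemize}
Statement (a) follows from \eqref{gap}. Statement (b) follows from (a) and the choice of $f_i^j$, because $|\lambda_i^j-df_i^j(\eta_i^j)|$ equals the length of the corresponding Riemannian step divided by $\eps_j$. Statement (c) holds in probability because $y^j$ has the fixed law $\mu_1$, and $\varphi_1$ is differentiable $\mu_1$-a.e.

By (b), $\eta^j\to\gamma$. After a further extraction, Lemma \ref{limit}(i) applies. We fix an outcome for which all these properties hold, together with the almost sure statements in the proof of Proposition \ref{reg}. Constants may now depend on this outcome. We write $\eps=\eps_j$, and $o(\cdot)$ refers to $j\to\infty$.

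\step{3}{the geodesics $\eta^j$ and $\gamma$ are $o(\sqrt\eps)$-close.}
We use moving coordinates along $\gamma$, with $K=\R^r\times\{0\}$. Let $\lambda^j=(q^j,p^j)$, with control $u^j$. We claim that
\begin{equation}\label{close}
\sup_{t\in[0,1]}\big(|q^j(t)|+|u^j(t)-\bar u(t)|\big)=o(\sqrt\eps).
\end{equation}
Write $p^j(0)-\bar p=(\zeta,\zeta')\in\R^r\times\R^{n-r}$, and put $\delta=|\zeta|+\eps$, so that $\delta\to0$. The covector $(0,\zeta')$ annihilates $Y(t,0)$. Therefore $q=0$, $p=\bar p+(0,\zeta')$ is a constant solution of \eqref{ham} with control $\bar u$. By (a) and Lipschitz dependence on the initial data, the left-hand side of \eqref{close} is $O(\delta)$. So we have to show that $\zeta=o(\sqrt\eps)$, and we may assume that $\zeta\neq0$.

Fix $c\in(0,1)$ and let $\xi=c\sqrt\eps\,(\zeta/|\zeta|,0)\in K$. The constants in the $O(\cdot)$ terms below do not depend on $c$. By \eqref{span}, there are controls $v_-,v_+$ of norm $O(|\xi|)$ with
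\[
\int_{-\theta}^0Y(t,0)v_-\dd t=\xi,\qquad\int_0^1Y(t,0)v_+\dd t=-\xi.
\]
Start at $\gamma_{-\theta}$, and use the control $\bar u+v_-$ on $[-\theta,0]$ and $u^j+v_+$ on $[0,1]$. Let $z_0,z_1$ be the positions at times $0,1$, and put $e=z_1-q^j(1)$. Then $z_0=\xi+O(|\xi|^2)$.

The differential $\mathcal D$ of $(z,v)\mapsto P^v_{0,1}(z)$ at $(q^j(0),u^j)$ differs by $O(\delta)$ from the map $(z,v)\mapsto z+\int_0^1Y(t,0)v\dd t$. Since $q^j(0)=o(\eps)$, we obtain
\[
e=\mathcal D(z_0-q^j(0),v_+)+O(|\xi|^2)+o(\eps),\qquad |e|=O(\delta|\xi|+|\xi|^2)+o(\eps).
\]
The identity $\bar u=Y(t,0)^T\bar p$, and \eqref{multiplier} for $\lambda^j$, give
\begin{align*}
\En_{-\theta,0}(\bar u+v_-)&=\En_{-\theta,0}(\bar u)+\la\bar p,\xi\ra+O(|\xi|^2),\\
\En_{0,1}(u^j+v_+)&=\En_{0,1}(u^j)+\la p^j(1),e\ra-\la p^j(0),\xi\ra+O(|\xi|^2)+o(\eps).
\end{align*}
By \eqref{HL}, the sum of these two energies is at least $\varphi_1(z_1)-\varphi_{-\theta}(\gamma_{-\theta})$. On the other hand, the equality case of \eqref{HL} and (a) give
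\[
\En_{-\theta,0}(\bar u)+\En_{0,1}(u^j)=\varphi_1(\eta_1^j)-\varphi_{-\theta}(\gamma_{-\theta})+o(\eps).
\]
Consequently,
\[
\varphi_1(z_1)-\varphi_1(\eta_1^j)\le\la p^j(1),e\ra-c\sqrt\eps\,|\zeta|+O(c^2\eps)+o(\eps).
\]
By (a), (b) and (c), the left-hand side equals $\la p^j(1),e\ra+o(|e|)+o(\eps)$. In view of the bound on $e$,
\[
(1-o(1))\,c\sqrt\eps\,|\zeta|\le O(c^2\eps)+o(\eps).
\]
Thus $\limsup_j|\zeta|/\sqrt\eps=O(c)$. Letting $c\to0$ proves \eqref{close}.

\step{4}{rescaling of the abnormal directions, and conclusion.}
Let $\chi^j$ be the non-focal function associated with $\eta^j$ in Proposition \ref{reg}. Let $(A_t,S_tA_t)$ be the corresponding solution of \eqref{lin} along $\lambda^j$. By \eqref{bounded} and the boundedness of $\lambda^j$, we have $\|S_0\|+\|S_1\|=O(1/\eps)$. By \eqref{MA},
\begin{equation}\label{MA2}
\sigma_t^j(\eta_t^j)\,w(t,q^j(t))\,|\det A_t|\quad\text{has the same value for }t=0,s,1.
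\end{equation}

Put $\Theta=\diag(I_r,\sqrt\eps\,I_{n-r})$, and substitute $\delta q=\Theta\tilde q$, $\delta p=\Theta^{-1}\tilde p$. The system \eqref{lin} keeps its form. Since $p^j\to\bar p$ uniformly and \eqref{close} holds, its new coefficients converge uniformly in $t$:
\[
\tilde W=\Theta^{-1}W\Theta\to0,\quad\tilde Z=\Theta Z\Theta\to0,\quad\tilde Y=\Theta^{-1}Y\to\begin{pmatrix}\bar Y\\0\end{pmatrix},\quad\tilde B=B\Theta\to(\bar B,\ 0).
\]
In the limit system, the first $r$ components solve the reduced system and the remaining ones are constant. In particular, $\tilde N_{a,b}\to\diag(\bar N_{a,b},0)$.

We next show that $\tilde S_s=\Theta S_s\Theta$ is bounded. If $\dot{\tilde q}=\tilde W\tilde q+\tilde Yv$, then \eqref{riccati} gives
\begin{align*}
\frac{d}{dt}\la\tilde S\tilde q,\tilde q\ra&=|v|^2-2\la\tilde B\tilde q,v\ra-\la\tilde Z\tilde q,\tilde q\ra-|(\tilde B+\tilde Y^T\tilde S)\tilde q-v|^2\\
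&\le|v|^2-2\la\tilde B\tilde q,v\ra-\la\tilde Z\tilde q,\tilde q\ra.
\end{align*}
Consider the linear map $(z,v)\mapsto\tilde q(s)$, where $\tilde q(0)=(0,z)$ and $z\in\R^{n-r}$. By \eqref{span}, it converges to a surjective map. So every unit vector is reached by a pair $(z,v)$ of bounded norm. For such a pair,
\[
\la\tilde S_0\tilde q(0),\tilde q(0)\ra=\eps\la S_0(0,z),(0,z)\ra=O(1).
\]
Integrating over $[0,s]$ bounds $\tilde S_s$ from above. The same argument on $[s,1]$, with $\tilde q(1)=(0,z)$, bounds it from below.

Let $\sigma=\limsup_j\sigma_s^j(\eta_s^j)$. We claim that, if $\sigma>0$, then $\sigma<\infty$ and
\begin{equation}\label{final}
\left(\frac{\bD(0,1)}{\sigma}\right)^{\frac1r}\ge\left(\frac{\bD(s,1)}{\rho_0(\gamma_0)}\right)^{\frac1r}+\left(\frac{\bD(0,s)}{\rho_1(\gamma_1)}\right)^{\frac1r}.
\end{equation}
Pass to a subsequence along which $\sigma_s^j(\eta_s^j)\to\sigma$ and $\tilde S_s$ converges. Normalize the rescaled solution by $\tilde A_s=I$. It then converges to a solution of the limit system, so that
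\[
\tilde A_t\to\begin{pmatrix}\bar A_t&*\\0&I\end{pmatrix}.
\]
Put $\bar J_t=w(t,0)|\det\bar A_t|$, and note that $\bar J_s>0$. By \eqref{MA2} and Lemma \ref{limit}(i),
\begin{equation}\label{ratio}
\bar J_i/\bar J_s=\sigma/\rho_i(\gamma_i),\qquad i=0,1.
\end{equation}
Thus $\sigma<\infty$, and $\bar A_0,\bar A_1$ are invertible. By \eqref{gram}, for $a<b$ in $\{0,s,1\}$,
\[
\tilde G(a,b)=\tilde A_b^{-1}\tilde N_{a,b}\tilde A_a^{-T}\to\diag(\bar G(a,b),0),\qquad\text{where }\ \bar G(a,b)=\bar A_b^{-1}\bar N_{a,b}\bar A_a^{-T}.
\]
The $r\times r$ matrices $\bar G$ are therefore positive semidefinite, and $\bar G(0,1)=\bar G(0,s)+\bar G(s,1)$. They also satisfy $\bD(a,b)=\bar J_a\bar J_b\det\bar G(a,b)$. Minkowski's inequality in dimension $r$, together with \eqref{ratio}, proves \eqref{final}.

Finally, let $R(\gamma)$ be the $r$-th power of the right-hand side of \eqref{final}, divided by $\bD(0,1)$, with the convention $0/0=0$. Then $R(\gamma)\le1/\sigma$; this is trivial if $\sigma=0$. Lemma \ref{limit}(ii) gives $R(\gamma)\le1/\rho_s(\gamma_s)<\infty$ almost surely, which implies \eqref{product}. \hfill$\square$

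\begin{remark}\label{corank1}
Let $M$ be a corank 1 Carnot group of dimension $k+1$. In this remark we use the notation of \cite{BKS2}: the structure matrix $\mathcal A$ has nonzero eigenvalues $\pm i\alpha_1,\dots,\pm i\alpha_d$, with $\alpha_d$ the largest, and $-d\varphi(x)=(p_x,p_z)$.

If $\mathcal Ap_x\ne0$, then $r=k+1$ and the weights in \eqref{reduced} are the coefficients $\tau^{k,\alpha}$ of that paper. If $\mathcal Ap_x=0$, then $r=k$. The explicit geodesics of Rizzi \cite{Ri} give
\[
\bD(a,a+t)=t^{k-2d}\prod_{i=1}^d\left(\frac{2\sin(\alpha_ip_zt/2)}{\alpha_ip_z}\right)^2,
\]
which is to be read as $t^k$ when $p_z=0$. The vertical derivative of the cost is at most $2\pi/\alpha_d$ in absolute value, so $|p_z|\le2\pi/\alpha_d$. Equality is excluded by $\bD(0,1)>0$. By concavity of the sine on $[0,\pi]$, the weights in \eqref{reduced} are at least $1-s$ and $s$. Thus
\[
\Jac(\psi_s)^{1/k}\ge1-s+s\Jac(\psi)^{1/k}.
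\]
Since $t\mapsto t^{k/(k+1)}$ is concave, the same inequality holds with exponent $1/(k+1)$. This is \cite[Theorem 1.1]{BKS2}. On this part of the transport, the proof in \cite{BKS2} obtains the exponent $1/(k-2d)$ from the product structure of the group, which has no counterpart in higher corank.
\end{remark}

\section{Applications}\label{appl}

In this section $M$ is either a Lie group with a left-invariant structure, or a complete sub-Riemannian manifold on which all transports between compactly supported, absolutely continuous measures are well posed. If $\MCP(0,N)$ holds, Theorem \ref{T2} and \eqref{mcp} give an optimal plan such that
\begin{equation}\label{power}
\int_Mh\dd\m\ge\int h(\gamma_s)R_s^n\dd\Pi,\qquad R_s=\frac{(1-s)^{N/n}}{\rho_0(\gamma_0)^{1/n}}+\frac{s^{N/n}}{\rho_1(\gamma_1)^{1/n}},
\end{equation}
for every Borel $h\ge0$. The deductions below follow the pattern of \cite{CMS,BKS2,BR}.

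\subsection{Entropy inequalities}

\begin{corollary}{\bf (Entropy inequality)}
Assume $\MCP(0,N)$. Let $U:[0,\infty)\to\R$ satisfy $U(0)=0$, and suppose that $\Psi(t)=t^nU(t^{-n})$ is convex and non-increasing on $(0,\infty)$. For the plan in \eqref{power} and $s\in(0,1)$, the measure $\mu_s$ is absolutely continuous and
\[
\int U(\rho_s)\dd\m\le(1-s)^{N-n+1}\int U\Big(\frac{\rho_0}{(1-s)^{N-n}}\Big)\dd\m+s^{N-n+1}\int U\Big(\frac{\rho_1}{s^{N-n}}\Big)\dd\m.
\]
\end{corollary}

\begin{proof}
Since $R_s>0$, \eqref{power} shows that $\mu_s\ll\m$ and that $\mathbb E(R_s^n\,|\,\gamma_s)\le1/\rho_s(\gamma_s)$. Hence $\mathbb E(R_s\,|\,\gamma_s)\le\rho_s(\gamma_s)^{-1/n}$. Monotonicity of $\Psi$ and Jensen's inequality give
\[
\int U(\rho_s)\dd\m=\mathbb E\,\Psi\big(\rho_s(\gamma_s)^{-1/n}\big)\le\mathbb E\,\Psi(R_s).
\]
Now write $R_s$ as a convex combination with coefficients $1-s$ and $s$, and use convexity once more.
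\end{proof}

\subsection{Brunn--Minkowski inequalities}

\begin{theorem}\label{TBM}{\bf (Measure contraction and Brunn--Minkowski)}
For every $N>0$, the following statements are equivalent:
\begin{itemize}
\item[(i)] $M$ satisfies $\MCP(0,N)$;
\item[(ii)] $\tau_s(\gamma)\ge s^{N/n}$ for all geodesics $\gamma$ and all $s\in(0,1)$;
\item[(iii)] inequality \eqref{BM} holds for all nonempty Borel sets $A,B$ and all $s\in(0,1)$.
\end{itemize}
In particular, every Carnot group of step two satisfies \eqref{BM}, and the least admissible $N$ is the least $N$ for which $\MCP(0,N)$ holds.
\end{theorem}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is \eqref{mcp}, and (iii)$\Rightarrow$(i) is the case $A=\{x\}$. Assume (ii), so that \eqref{power} holds. By inner regularity we may suppose that $A$ and $B$ are compact. If both have positive measure, we apply \eqref{power} to the normalized restrictions of $\m$, with $h=\mathbf 1_{Z_s(A,B)}$. In general, we apply this case to the closed $1/j$-neighborhoods $A_j,B_j$ of the two sets. By compactness of geodesics, the compact sets $Z_s(A_j,B_j)$ decrease to $Z_s(A,B)$, and \eqref{BM} follows in the limit. The last assertion follows from \cite[Theorem 2]{BaR}.
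\end{proof}

\subsection{Borell--Brascamp--Lieb inequalities}
Let $M_s^p(a,b)=((1-s)a^p+sb^p)^{1/p}$ if $ab\ne0$, and let $M_s^p(a,b)=0$ otherwise. For $p=0,\pm\infty$ we take the usual limits.

\begin{corollary}{\bf (Borell--Brascamp--Lieb inequality)}
Assume $\MCP(0,N)$, and let $s\in(0,1)$ and $p\ge-1/n$. Let $f,g,h\ge0$ be integrable Borel functions such that
\[
h(\gamma_s)\ge M_s^p\left(\frac{f(\gamma_0)}{(1-s)^{N-n}},\frac{g(\gamma_1)}{s^{N-n}}\right)\quad\text{for every geodesic }\gamma.
\]
Then
\[
\int h\dd\m\ge M_s^{\frac p{1+np}}\Big(\int f\dd\m,\int g\dd\m\Big).
\]
\end{corollary}

\begin{proof}
By truncation, we may assume that $f$ and $g$ have compact support and positive integrals. Take $\rho_0=f/\int f$ and $\rho_1=g/\int g$, and observe that
\[
R_s^n=M_s^{1/n}\left(\frac{(1-s)^{N-n}}{\rho_0(\gamma_0)},\frac{s^{N-n}}{\rho_1(\gamma_1)}\right).
\]
H\"older's inequality for means \cite[Lemma 10.1]{Ga} states that
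\[
M_s^p(a,b)\,M_s^{1/n}(a',b')\ge M_s^{p/(1+np)}(aa',bb').
\]
So $h(\gamma_s)R_s^n$ is almost surely at least the claimed lower bound, and we conclude by \eqref{power}.
\end{proof}

\begin{remark}
Suppose that the transports are well posed and that $\MCP(0,N)$ holds with $N\ge n$. As Milman \cite{Mi} observed in the ideal and corank 1 cases, \eqref{main} and the comparison of power means give
\[
\rho_s(\gamma_s)^{-1/N}\ge2^{\frac nN-1}\big((1-s)\rho_0(\gamma_0)^{-1/N}+s\rho_1(\gamma_1)^{-1/N}\big).
\]
This is his quasi curvature-dimension condition $\mathsf{QCD}(2^{N-n},0,N)$. By Theorem \ref{T1}, it holds on every Carnot group of step two.
\end{remark}

\end{document}
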